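\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}\newcommand{\BR}{\mathbb R}
\newcommand{\CO}{\mathcal O}\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}\newcommand{\CZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}
\newcommand{\fw}{\mathfrak w}\newcommand{\N}{\mathrm N}
\newcommand{\ep}{\varepsilon}
\newcommand{\rad}{\operatorname{rad}}\newcommand{\rank}{\operatorname{rank}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Counting solvable twists of Fermat and hyperelliptic curves}
\author{Claude}
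\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove power-saving bounds for the number of twists of a cyclic cover of the line that have a nontrivial rational point. Over a number field containing the $p$-th roots of unity, $p\geq5$, the number of solvable equations $x^p+y^p=\delta$ of conductor at most $X$ lies between $X^{2/p-\ep}$ and $X^{3/p+\ep}$, unconditionally. We also prove an unconditional estimate for large square divisors of binary forms of any degree. Combined with $abc$, it gives a power saving for the quadratic twists of every hyperelliptic curve $y^2=f(x)$ over $\BQ$, genus two included, and it proves Granville's conjectured asymptotic formula whenever the irreducible factors of $f$ have degree less than $(g-1)/4$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Twisted Fermat curves}
Let $p\geq5$ be a prime and $F$ a number field. A. Diaconu and Y. Tian \cite{DT} construct, over certain totally real fields, infinitely many $\delta$ for which $x^p+y^p=\delta$ has no solution. When $\mu_p\subset F$, J. Shu \cite{Shu} deduces from a distribution law for Selmer groups that the unsolvable $\delta\in F^\times/F^{\times p}$ have proportion at least $\prod_{i\geq1}(1+p^{-i})^{-1}$, in the ordering of Klagsbrun--Mazur--Rubin \cite{KMR}.

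Much more should be true. Points of small height produce about $X^{2/p}$ solvable classes of conductor at most $X$, and one expects few others. Our first result determines this exponent to within a factor $3/2$. The \emph{conductor} of $\delta\in F^\times/F^{\times k}$ is the product of the finite places $v$ with $k\nmid v(\delta)$, and $\N_\delta$ denotes its norm.

\begin{thm}\label{fermat}
Suppose $p\geq5$ and $\mu_p\subset F$. For every $\ep>0$ and all large $X$,
\[X^{2/p-\ep}\leq\left|\{\delta\in F^\times/F^{\times p}:\N_\delta\leq X,\ x^p+y^p=\delta\text{ has a solution in }F\}\right|\leq X^{3/p+\ep}.\]
\end{thm}
\begin{proof}
Let $\zeta$ generate $\mu_p$. Apply Theorem \ref{main} to $\Phi=x^p+y^p$, with $k=p$ and the $p$ cubic divisors $(x+\zeta^jy)(x+\zeta^{j+1}y)(x+\zeta^{j+2}y)$. Each root of $\Phi$ belongs to three of them.
\end{proof}

There are $\gg X$ classes with $\N_\delta\leq X$, so the proportion of solvable ones is $O(X^{-1+3/p+\ep})$. The same method gives a finiteness statement.

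\begin{thm}\label{finite}
Suppose $p\geq5$ and $\mu_p\subset F$. Among the $\delta\in F^\times/F^{\times p}$ whose conductor has at most $p-3$ prime factors, only finitely many are of the form $x^p+y^p$ with $x,y\in F$.
\end{thm}

\subsection{Solvable twists of cyclic covers}
Let $\Phi\in\CO_F[x,y]$ be a binary form of degree $n$ which is separable, i.e. has nonzero discriminant. Let $k\geq2$ divide $n$. Call $\delta\in F^\times/F^{\times k}$ \emph{solvable} if $\Phi(x,y)=\delta z^k$ has a solution in $F$ with $z\neq0$. Let $\CN_\Phi(X)$ be the number of solvable $\delta$ with $\N_\delta\leq X$. Put
\[\nu=5\ \text{ if }k=2,\qquad \nu=4\ \text{ if }k\in\{3,6\},\qquad \nu=3\ \text{ otherwise}.\]
Let $G_1,\dots,G_h\in F[x,y]$ be divisors of $\Phi$, and assume
\begin{itemize}
\item[({\bf H1})] each $G_j$ has degree at least $\nu$;
\item[({\bf H2})] each root of $\Phi$ in $\BP^1(\overline F)$ is a root of at most $r$ of the $G_j$.
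\end{itemize}

\begin{thm}\label{main}
Under $({\bf H1})$ and $({\bf H2})$, for every $\ep>0$ and all large $X$,
\[X^{2/n-\ep}\leq\CN_\Phi(X)\leq X^{r/h+\ep}.\]
In particular, if $n\geq\nu$ and $\Phi$ splits into linear factors over $F$, then $\CN_\Phi(X)\ll X^{\nu/n+\ep}$.
\end{thm}

For the last assertion, arrange the $n$ linear factors in a circle and take the products of $\nu$ consecutive ones.

\subsection{Quadratic twists of hyperelliptic curves}
Let $f\in\BZ[x]$ be separable of degree $2g+1$ or $2g+2$, with $g\geq2$. Put $n=2g+2$ and $\Phi(x,y)=y^nf(x/y)$. Let $\CN_f(X)$ be the number of squarefree integers $d$ with $|d|\leq X$ for which the curve $dy^2=f(x)$ has a rational point other than a Weierstrass point. A. Granville \cite{Gr07} conjectures that
\begin{equation}\label{granville}
\CN_f(X)\sim\kappa_fX^{1/(g+1)}\qquad\text{for some }\kappa_f>0.
\end{equation}
Assuming the $abc$ conjecture, he proves $\CN_f(X)\ll X^{1/(g-1)+\ep}$, which is trivial for $g=2$. Under the same assumption he proves (\ref{granville}) when $f$ is a product of linear factors and $g$ is large. K\"onig and Legrand \cite{KL} extend the conditional upper bound to Galois covers. A logarithmic saving is obtained unconditionally in \cite{QF}. We know of no earlier unconditional power saving, and Theorem \ref{main} gives the following.

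\begin{coro}\label{split}
If all roots of $f$ are rational, then $\CN_f(X)\ll X^{5/(2g+2)+\ep}$. If $\Phi$ is a product of $h$ forms over $\BQ$ of degree at least $5$, then $\CN_f(X)\ll X^{1/h+\ep}$.
\end{coro}

Our next result goes beyond what $abc$ was known to imply. Here and below, $m$ is the largest degree of an irreducible factor of $\Phi$ over $\BQ$.

\begin{thm}\label{hyper}
Assume the $abc$ conjecture over $\BQ$, and put $\sigma=\frac{2m}{2m+1}\cdot\frac1{g-1}$.
\begin{itemize}
\item[(1)] For every $f$ we have $\CN_f(X)\ll X^{1/(g+1)}+X^{\sigma+\ep}$. In particular, $\CN_f(X)\ll X^{12/13+\ep}$ for every curve of genus two.
\item[(2)] If $m<(g-1)/4$, then Granville's conjecture $(\ref{granville})$ holds, with $\kappa_f$ given by $(\ref{kappa})$.
\end{itemize}
\end{thm}

The new input is unconditional. Call a pair of integers \emph{primitive} if they are coprime, and let its \emph{height} be $\max(|x|,|y|)$. The lattice method of Greaves \cite{Gre} shows that $O(H^\ep(H^2/Z+Z))$ primitive pairs of height at most $H$ have $z^2\mid\Phi(x,y)$ for some $z\asymp Z$. This saves nothing at $Z=H^2$, and $abc$ only excludes $Z>H^{2+\ep}$. We save a power at this point, in every degree.

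\begin{thm}\label{square}
Let $\Phi\in\BZ[x,y]$ be any separable binary form. Let $H\geq1$, $Q=H^{4m/(2m+1)}$ and $Z\geq Q$. The number of primitive pairs of height at most $H$ such that $\Phi(x,y)\neq0$ and $z^2\mid\Phi(x,y)$ for some $Q\leq z\leq Z$ is
\[O\left(H^\ep\left(Q+Z^{1-1/(2m)}\right)\right).\]
For $Z\ll H^{2+\ep}$ this is $O(QH^{2\ep})$.
\end{thm}

\subsection{Some general remarks}
A point on a twist splits the conductor into parts, one for each factor of $\Phi$. A part coming from at least $\nu$ roots determines the point up to $X^\ep$ possibilities, whatever its height. Hence only the smallest part has to be counted, and this gives Theorem \ref{main}. The descent is that of Darmon and Granville \cite{DG}. Rank bounds for the number of points on twists go back to Silverman \cite{Si}. Uniform bounds on curves built from a few linear factors are also used by Bombieri, Granville and Pintz \cite{BGP}.

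For Theorem \ref{square} we pass to the field $\BQ(\theta)$ of a root and replace $z$ by a small algebraic integer $w$, as Nair \cite{Na} does for power-free values. Determinant methods for such values treat high powers or small degrees; see \cite{Xi,OAI}. The new step is to let $w$ run along a line $s-u$, with $u$ fixed and $s\in\BZ$. Then $x/y$ and $s$ approximate $\theta$ and $u$ modulo the same ideal, to orders two and one. An auxiliary polynomial of Thue--Siegel type forces an algebraic relation between them, and a Wronskian controls the case where $x/y$ is a rational function of $s$.

According to \cite[\S1.3]{Bu} and \cite{As}, formal proofs of the $abc$ inequality and of an effective Mordell bound have recently been announced by Alp\"oge and an anonymous collaborator. We have not examined them, so we keep $abc$ as an explicit hypothesis. It is used only in Theorem \ref{hyper} and Corollary \ref{sqfree}, which become unconditional if the announcement is accepted. Under $abc$, the upper bounds of Theorem \ref{fermat} and Corollary \ref{split} are not the best available. Their point is that they need no bound on heights.

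Two limitations should be stated. Theorem \ref{main} does not reach the expected exponent $2/n$, and it gives no saving for $x^p+y^p$ over $\BQ$. Also, we do not prove (\ref{granville}) for irreducible $f$, even under $abc$. The table compares the exponents of $X$ in $\CN_f(X)$.

\begin{table}[h]
\begin{tabular}{|l|c|c|c|c|}
\hline
$g$&2&3&4&5\\ \hline
Conjecture (\ref{granville})&$1/3$&$1/4$&$1/5$&$1/6$\\ \hline
\cite{Gr07}: any $f$, under $abc$&$1$&$1/2$&$1/3$&$1/4$\\ \hline
Theorem \ref{hyper}: any $f$, under $abc$&$12/13$&$8/17$&$20/63$&$6/25$\\ \hline
Corollary \ref{split}: rational roots, unconditional&$5/6$&$5/8$&$1/2$&$5/12$\\ \hline
\end{tabular}
\end{table}

Implied constants may depend on the field, the form, $k$ and $\ep$. The value of $\ep>0$ may change from line to line. We write $\omega$ for the number of distinct prime factors.

\section{Examples and applications}
\subsection{Fermat curves over smaller fields}
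Let $e=[F(\mu_p):F]\geq3$. Besides $x+y$, the form $x^p+y^p$ has $(p-1)/e$ irreducible factors of degree $e$ over $F$. Theorem \ref{main} gives $\CN_\Phi(X)\ll X^{e/(p-1)+\ep}$. This is a power saving unless $F\cap\BQ(\mu_p)=\BQ$.

\subsection{Sums of two rational powers}
Let $n$ be odd and composite, with $\tau(n)$ divisors. The form $x^n+y^n$ has a cyclotomic factor of degree $\varphi(e)\geq4$ for each divisor $e\geq5$ of $n$, and the further factor $x^3+y^3$ if $3\mid n$. These are $\tau(n)-1$ coprime divisors of degree at least $\nu=3$. Apply Theorem \ref{main} and sum over the largest $n$-th power dividing the integer. We find that
\[O\left(X^{1/(\tau(n)-1)+\ep}\right)\]
integers up to $X$ are sums of two rational $n$-th powers. For instance, there are $O(X^{1/2+\ep})$ sums of two rational ninth powers.

\subsection{Hyperelliptic curves}
Let $f$ be a separable product of $h$ irreducible polynomials of the same degree $m$. The condition of Theorem \ref{hyper}.(2) holds if $(h-8)m>4$. Thus $abc$ implies (\ref{granville}) for any thirteen such factors, and for any nine if $m\geq5$.

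\subsection{Squarefree values}
Granville \cite{Gr98} deduces from $abc$ the density of squarefree values of polynomials and binary forms, without an error term. For polynomials, Murty and Pasten \cite{MP} obtain a logarithmic saving from $abc$ over number fields. For binary forms, Theorem \ref{square} yields a power saving. Let $\varrho(q)$ be the number of roots of $\Phi$ in $\BP^1(\BZ/q\BZ)$.

\begin{coro}\label{sqfree}
Assume $abc$, and let $\Phi\in\BZ[x,y]$ be a separable binary form with $m\geq2$. The number of primitive pairs $1\leq x,y\leq H$ with $\Phi(x,y)$ squarefree is
\[\frac{H^2}{\zeta(2)}\prod_p\left(1-\frac{\varrho(p^2)}{p^2+p}\right)+O\left(H^{2-\frac2{2m+1}+\ep}\right).\]
\end{coro}

The proofs of Theorem \ref{finite} and Corollary \ref{sqfree} are given in Section \ref{supp}.

\section{Descent on a factor of the form}
\subsection{Partial conductors}
Let $F,\Phi,k$ be as in Theorem \ref{main}. Let $M$ be a number field containing $F$ over which $\Phi=L_1\cdots L_n$ with $L_i$ linear. Fix one scalar multiple of each divisor $G$ of $\Phi$ over $F$. Choose a finite set $S$ of places of $F$, containing the archimedean ones, such that at every place of $M$ not above $S$:
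\begin{itemize}
\item the $L_i$ have integral coefficients, and their pairwise determinants are units;
\item each $G$ is a unit times a product of some of the $L_i$.
\end{itemize}

Let $t\in\BP^1(F)$ with $\Phi(t)\neq0$. It determines the solvable class $\delta(t)=\Phi(x,y)\bmod F^{\times k}$, where $t=(x:y)$, and every solvable class arises in this way. For $v\notin S$, scale $(x,y)$ so that $\min(v(x),v(y))=0$, and put $v(G;t)=v(G(x,y))$. With this scaling,
\begin{equation}\label{one}
\text{at each place of $M$ above $v$, at most one }L_i(x,y)\text{ is a non-unit.}
\end{equation}

\begin{defn}
The partial conductor $\ff_G(t)$ is the product of the $v\notin S$ with $k\nmid v(G;t)$.
\end{defn}

\begin{lem}\label{product}
Under $({\bf H2})$, we have $\prod_{j=1}^h\N\ff_{G_j}(t)\leq\N_{\delta(t)}^{\,r}$.
\end{lem}
\begin{proof}
Let $v\notin S$. By (\ref{one}), $v(G_j;t)$ equals $v(\Phi;t)$ for at most $r$ indices $j$, and it is zero for the others. Since $k\mid n$, we have $v(\Phi;t)\equiv v(\delta(t))\bmod k$. So $v$ divides at most $r$ of the $\ff_{G_j}(t)$, and it divides none unless it divides the conductor of $\delta(t)$.
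\end{proof}

\subsection{Points with a given partial conductor}
We use the uniform Mordell theorem of Dimitrov--Gao--Habegger \cite{DGH}, in the explicit form of Yu--Yuan--Zhou \cite{YYZ}. For a curve $D$ of genus $g_D\geq2$ over a number field $E$, with Jacobian $J$,
\begin{equation}\label{uniform}
|D(E)|\leq10^{13}g_D^8\,2^{\rank J(E)}.
\end{equation}

\begin{prop}\label{key}
Suppose $\deg G\geq\nu$. There is a constant $c$ such that, for every squarefree ideal $\fa$ of $\CO_F$, at most $c^{1+\omega(\fa)}$ points $t$ satisfy $\ff_G(t)\mid\fa$. In particular their number is $O((\N\fa)^\ep)$.
\end{prop}
\begin{proof}
Let $q$ be the largest prime power dividing $k$, and let $\ell$ be the prime dividing $q$. Then $q=2$, $q=3$ or $q\geq4$ according as $\nu=5$, $4$ or $3$. Number the linear forms so that $L_1,\dots,L_\nu$ divide $G$. Let $D\to\BP^1$ be the smooth projective cover obtained by adjoining $q$-th roots of $L_i/L_\nu$ for $1\leq i<\nu$. It is geometrically connected of degree $q^{\nu-1}$, and Riemann--Hurwitz gives
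\[2g_D-2=q^{\nu-1}\left(\nu(1-1/q)-2\right)>0.\]
Enlarge $M$, independently of $\fa$, so that it contains $\mu_q$ and so that $J[\ell]\subset J(M)$. Let $\Sigma$ consist of the places of $M$ that lie above $S$, divide $\ell\fa$, or are of bad reduction for $J$. Then $|\Sigma|\ll1+\omega(\fa)$. For $e\in\{\ell,q\}$ put
\[M(\Sigma,e)=\{\gamma\in M^\times/M^{\times e}: e\mid V(\gamma)\text{ for all places }V\notin\Sigma\}.\]
By the unit theorem and the finiteness of the class group, $\log|M(\Sigma,e)|\ll|\Sigma|$.

Suppose $\ff_G(t)\mid\fa$. By (\ref{one}), the classes $\gamma_i$ of $(L_i/L_\nu)(t)$ lie in $M(\Sigma,q)$. Thus there are $\exp(O(|\Sigma|))$ possibilities for $(\gamma_i)_{i<\nu}$. Fix one, and let $E=M(\gamma_1^{1/q},\dots,\gamma_{\nu-1}^{1/q})$. Every $t$ with these classes is the image of a point of $D(E)$. By (\ref{uniform}), it remains to prove $\rank J(E)\ll|\Sigma|$.

Let $\Pi_M$ and $\Pi_E$ be the Galois groups of the maximal pro-$\ell$ extensions of $M$ and $E$ unramified outside $\Sigma$. By Kummer theory, $\Pi_M$ has $\dim_{\mathbb F_\ell}M(\Sigma,\ell)\ll|\Sigma|$ topological generators. The extension $E/M$ is a Galois $\ell$-extension unramified outside $\Sigma$. So $\Pi_E$ is an open subgroup of $\Pi_M$ of index at most $q^{\nu-1}$. By Schreier's bound, it too has $O(|\Sigma|)$ generators. Finally, the Kummer map embeds $J(E)/\ell J(E)$ in $\operatorname{Hom}(\Pi_E,J[\ell])$, which gives the rank bound.
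\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $\N_{\delta(t)}\leq X$. By Lemma \ref{product}, some $j$ has $\N\ff_{G_j}(t)\leq X^{r/h}$. There are $O(X^{r/h})$ ideals of such norm, and each accounts for $O(X^\ep)$ points by Proposition \ref{key}. This proves the upper bound.

Let $H_F$ be the multiplicative height on $\BP^1(F)$ relative to $F$. The product formula gives $\N_{\delta(t)}\ll H_F(t)^n$. By Schanuel's theorem \cite{Sch}, $\gg X^{2/n}$ points $t$ therefore have $\N_{\delta(t)}\leq X$. By Proposition \ref{key} with $G=\Phi$, each class $\delta$ comes from $O(X^\ep)$ of them. This proves the lower bound.
\end{proof}

\section{Square divisors of binary forms}
In this section the base field is $\BQ$. The main step is the following.

\begin{prop}\label{anchor}
Let $G\in\BZ[x,y]$ be an irreducible form of degree $m\geq2$, and put $a=G(1,0)$. Suppose $H^2\leq Z^{1+1/(2m)}$. Let $\CZ$ be the set of integers $z\in(Z/2,Z]$, prime to $a\operatorname{disc}(G)$, such that $z^2\mid G(x,y)$ for some primitive pair of height at most $H$. Then
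\[|\CZ|\ll Z^{1-1/(2m)+\ep}.\]
\end{prop}

We may assume that $Z$ is large. Put $B=Z^{1/m}$, so that
\begin{equation}\label{HB}
H\leq B^{(2m+1)/4},\qquad H^2/Z\leq B^{1/2}.
\end{equation}

\subsection{Lines of algebraic integers}
Let $\theta$ be a root of $G(t,1)$ and let $L=\BQ(\theta)$. For $\xi\in L$, let $\|\xi\|$ be the largest absolute value of a conjugate of $\xi$. For each $z\in\CZ$ choose one pair $(x,y)$ as in the proposition, and put $\beta=a(x-\theta y)\in\CO_L$.

Let $p\mid z$. Then $p\nmid y$, and $x/y$ is a simple root of $G(t,1)$ modulo $p$. It lifts to a root $\theta_p\in\BZ_p$, and $v_p(x-\theta_py)=v_p(G(x,y))$. The root $\theta_p$ defines a prime $\fp$ of $L$ with $L_\fp=\BQ_p$. The ideal $\fw=\prod_{p\mid z}\fp^{v_p(z)}$ therefore satisfies
\begin{equation}\label{ideal}
\N\fw=z,\qquad\fw^j\cap\BZ=z^j\BZ\quad(j\geq1),\qquad\beta\in\fw^2.
\end{equation}
By Minkowski's theorem, choose $0\neq w\in\fw$ with $\|w\|\ll B$. Then $(w)=\fw\fc$ with $\N\fc\ll1$. Fix a positive integer $c_0$, depending only on $G$, that lies in all these ideals $\fc$. Then
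\begin{equation}\label{integral}
c_0^2\beta/w^2\in\CO_L.
\end{equation}

Fix a decomposition of abelian groups $\CO_L=\BZ\oplus\CO'$, and write
\[w=s-u,\qquad s\in\BZ,\quad u\in\CO',\quad |s|,\|u\|\ll B.\]
There are $O(B^{m-1})$ possibilities for $u$. Let $\CZ_u$ be the set of $z\in\CZ$ with a given $u$. Since $B^{m-1/2}=Z^{1-1/(2m)}$, Proposition \ref{anchor} will follow from the uniform bound
\begin{equation}\label{line}
|\CZ_u|\ll B^{1/2+\ep}.
\end{equation}
Each $s$ belongs to $O(1)$ elements of $\CZ_u$, because $z=|\N_{L/\BQ}(s-u)|/\N\fc$. So in proving (\ref{line}) we may count either $z$ or $s$.

\subsection{The auxiliary polynomial}
\begin{lem}\label{aux}
There is a nonzero $\Psi\in\BZ[x,y,s]$, homogeneous in $(x,y)$, of degree $O(1)$ and with coefficients $B^{O(1)}$, which vanishes at the triples $(x,y,s)$ of all $z\in\CZ_u$.
\end{lem}
\begin{proof}
Let $r$ be a large multiple of $m$, depending only on $m$. Put $D_1=(2m-1)r/m$ and $D_2=mr$. Consider the polynomials
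\[\Psi=\sum_{i=0}^{D_1}\sum_{j=0}^{D_2}c_{ij}\,x^iy^{D_1-i}s^j,\qquad c_{ij}\in\BZ,\quad0\leq c_{ij}\leq B^{D_2-j}.\]
There are at least $B^{E_1}$ of them, where
\[E_1=\tfrac12(D_1+1)D_2(D_2+1)=m\left(m-\tfrac12\right)r^3+O(r^2).\]
Expand each of them as
\begin{equation}\label{taylor}
\Psi=\sum_{i,j}\gamma_{ij}\,(x-\theta y)^iy^{D_1-i}(s-u)^j.
\end{equation}
Then $a^{D_1}\gamma_{ij}\in\CO_L$ and $\|\gamma_{ij}\|\ll B^{D_2-j}$. Hence $\gamma_{ij}$ takes $O(B^{m(D_2-j)})$ values. The vector $(\gamma_{ij})_{2i+j<2r}$ therefore takes $O(B^{E_2})$ values, where
\[E_2=m\sum_{\substack{i,j\geq0\\2i+j<2r}}(D_2-j)=m\left(r^2D_2-\tfrac23r^3\right)+O(r^2)=m\left(m-\tfrac23\right)r^3+O(r^2).\]
Fix $r$ so large that $E_1>E_2$. For large $B$, two of the polynomials have the same vector. Their difference, again called $\Psi$, is nonzero and satisfies $|c_{ij}|\leq B^{D_2-j}$ and $\gamma_{ij}=0$ for $2i+j<2r$.

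Now evaluate at the triple of some $z\in\CZ_u$. The ideal $\fw$ is prime to $a$, and we have $\beta\in\fw^2$ and $s-u\in\fw$. So (\ref{taylor}) and (\ref{ideal}) show that $z^{2r}$ divides the integer $\Psi(x,y,s)$. On the other hand, (\ref{HB}) gives
\[|\Psi(x,y,s)|\ll H^{D_1}B^{D_2}\leq B^{2mr-r/(4m)},\]
while $z^{2r}\gg B^{2mr}$. Thus $\Psi(x,y,s)=0$ once $B$ is large.
\end{proof}

The irreducible factors of $\Psi$ in $\BZ[x,y,s]$ are homogeneous in $(x,y)$. By Gelfond's inequality they have coefficients $B^{O(1)}$. It suffices to prove (\ref{line}) for the triples on one such factor $\Psi_1$. Let $e$ be its degree in $(x,y)$.

If $e=0$, there are $O(1)$ values of $s$.

If $e\geq2$, then $\Psi_1(t,1,s)$ is irreducible in $\BQ[t,s]$, of degree $e$ in $t$. It vanishes at $t=x/y$, where $y\neq0$ since $\gcd(y,z)=1$. We use Walkowiak's form of Hilbert's irreducibility theorem \cite{Wa}. It states that an irreducible polynomial in $\BZ[t,s]$ of bounded degree, with degree at least $2$ in $t$ and coefficients at most $C$, becomes reducible over $\BQ$ for $O(B^{1/2}(\log BC)^{O(1)})$ integers $|s|\leq B$. The degree in $t$ drops for only $O(1)$ values of $s$. So there are $O(B^{1/2+\ep})$ values of $s$ in this case.

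\subsection{Factors of degree one}
The next lemma treats the remaining case $e=1$. It completes the proof of (\ref{line}), and hence of Proposition \ref{anchor}.

\begin{lem}
Let $P_1,P_2\in\BZ[s]$ be coprime in $\BQ[s]$, of degree at most $D_2$ and with coefficients $B^{O(1)}$. Then $O(B^{1/2+\ep})$ elements of $\CZ_u$ satisfy $P_2(s)x=P_1(s)y$.
\end{lem}
\begin{proof}
For such an element, $(P_1(s),P_2(s))=b\,(x,y)$ with $b$ a nonzero integer. Write, as polynomials in $s$,
\[a(P_1(s)-\theta P_2(s))=R_0+R_1(s-u)+(s-u)^2R(s),\]
with $R_0,R_1\in\CO_L$ and $R\in\CO_L[s]$. We have $\|R_0\|,\|R_1\|\leq B^{O(1)}$. At our values of $s$, the left side is $b\beta\in\fw^2$. Hence $R_0\in\fw$. If $R_0=0$, then $R_1w\in\fw^2$, so $c_0R_1\in\fw$. Unless $R_0=R_1=0$, taking norms shows that $z$ divides a fixed nonzero integer of size $B^{O(1)}$. This leaves $O(B^\ep)$ values of $z$.

Suppose $R_0=R_1=0$. The polynomial $P_1-\theta P_2$ is nonzero, so it is now nonconstant. As $P_1$ and $P_2$ are coprime, $P_1'P_2-P_1P_2'$ is not the zero polynomial. The integer $b$ divides a fixed nonzero integer of size $B^{O(1)}$, namely the resultant of $P_1$ and $P_2$. So we may fix $b$, at the cost of a factor $B^\ep$.

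Since $R(s)=b\beta/w^2$, we see from (\ref{integral}) that $b$ divides $P_1(s)$, $P_2(s)$ and $c_0^2R(s)$. Apply Lemma \ref{progression} to $P_1$, $P_2$ and the coordinates of $c_0^2R$ in an integral basis. The integers $s$ with these three divisibilities form a union of $O(B^\ep)$ residue classes. Fix one of them, $s=s_0+q\tau$ with $\tau\in\BZ$, and regard
\[x=P_1(s)/b,\qquad y=P_2(s)/b,\qquad\alpha=c_0^2R(s)/b,\qquad w=s-u\]
as polynomials in $\tau$. They take integral values at \emph{all} integers $\tau$. So, with $N=D_2!$, the polynomials $Nx$, $Ny$ and $N\alpha$ have integral coefficients. Moreover, identically in $\tau$,
\[c_0^2a(x-\theta y)=w^2\alpha.\]
Differentiate in $\tau$ and evaluate at a value belonging to some $z\in\CZ_u$. This gives
\[Nc_0^2a(x'-\theta y')=w\,(2qN\alpha+wN\alpha')\in\fw.\]
Put $W=x'y-xy'$, a nonzero polynomial in $\tau$. Then
\[Nc_0^2aW=y\cdot Nc_0^2a(x'-\theta y')-Nc_0^2y'\cdot\beta\in\fw\cap\BZ=z\BZ.\]
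So, apart from the $O(1)$ zeros of $W$, our values of $\tau$ satisfy $|W(\tau)|\gg Z$.

The set of real $\tau$ with $|x(\tau)|,|y(\tau)|\leq H$ is a union of $O(1)$ compact intervals. On such an interval of length $\lambda>0$, Markov's inequality for polynomials gives $|x'|,|y'|\ll H/\lambda$, and hence $|W|\ll H^2/\lambda$. If the interval contains an integer with $|W(\tau)|\gg Z$, then $\lambda\ll H^2/Z$. By (\ref{HB}), it then contains $O(B^{1/2})$ integers. The lemma follows.
\end{proof}

\subsection{Passage to reducible forms}
\begin{proof}[Proof of Theorem \ref{square}]
We may assume that $H$ is large and $Z\ll H^{n/2}$, where $n=\deg\Phi$. Let $G_j\in\BZ[x,y]$ be the irreducible factors of $\Phi$. Let $S$ be the set of primes dividing the content of $\Phi$, a resultant of two of the $G_j$, or the leading coefficient or discriminant of a nonlinear $G_j$. If $z^2\mid\Phi(x,y)$ with $(x,y)$ primitive, then $z$ is a product of primes of $S$ and of integers $z_j$ prime to $S$ with $z_j^2\mid G_j(x,y)$. Note that $Q\geq H^{4/3}$.

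First suppose some $z_j\geq Q$. Then $G_j$ is not linear, and $H^2\leq z_j^{1+1/(2m)}$. Since $\deg G_j\leq m$, Proposition \ref{anchor} applies on dyadic ranges and leaves $O(Z^{1-1/(2m)+\ep})$ values of $z_j$. By Lemma \ref{lattice}.(1), each accounts for $O(H^\ep(H^2/z_j^2+1))=O(H^\ep)$ pairs.

Next suppose all $z_j<Q$. Then $z$ has a divisor $z'$ with $H^2/Q\leq z'\leq Q$. Indeed, if some $z_j\geq H^2/Q$, take $z'=z_j$. Otherwise multiply the $z_j$ and the prime factors from $S$ together, one at a time, until the product first reaches $H^2/Q$. It is then at most $(H^2/Q)^2\leq Q$. By Lemma \ref{lattice}.(1), the number of pairs in this case is
\[\ll H^\ep\sum_{H^2/Q\leq z'\leq Q}\left(H^2/z'^2+1\right)\ll H^\ep Q.\]
The last assertion of the theorem holds because $2-1/m\leq4m/(2m+1)$.
\end{proof}

\section{The number of solvable quadratic twists}
In this section we assume $abc$. We use it only through the following consequence, due to Elkies and Langevin; see \cite[Theorem 5]{Gr98}. If $\Phi\in\BZ[x,y]$ is separable of degree $n$, and $(x,y)$ is primitive of height $H$ with $\Phi(x,y)\neq0$, then
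\[\rad\Phi(x,y)\gg H^{n-2-\ep}.\]
Write $\Phi(x,y)=dz^2$ with $d=d(x,y)$ squarefree and $z=z(x,y)>0$. Then $|d|z\gg H^{n-2-\ep}$ and $|d|z^2\ll H^n$, so that
\begin{equation}\label{abc}
z\ll H^{2+\ep},\qquad|d|\gg H^{n-4-\ep}.
\end{equation}

Now let $f$, $\Phi$ and $\sigma$ be as in Theorem \ref{hyper}, so that $n=2g+2\geq6$. Let $\CR(X)$ be the set of primitive pairs with $\Phi(x,y)\neq0$ and $|d(x,y)|\leq X$. Then $\CN_f(X)$ is the number of values of $d$ on $\CR(X)$. By (\ref{abc}), the pairs in $\CR(X)$ have height at most $H_0=X^{1/(n-4)+\ep}$ when $X$ is large.

\begin{prop}\label{tail}
For $T\geq1$, the number of pairs in $\CR(X)$ with $z\geq T$ is $O(X^{2/n}T^{-1/4}+X^{\sigma+\ep})$.
\end{prop}
\begin{proof}
Put $Q=H_0^{4m/(2m+1)}$, so that $Q\ll X^{\sigma+\ep}$. By (\ref{abc}) and Theorem \ref{square}, there are $O(X^{\sigma+\ep})$ pairs with $z\geq Q$. For each $z<Q$, apply Lemma \ref{lattice}.(2) with $q=z^2$ and $Y=Xz^2$. The pairs with $T\leq z<Q$ number
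\[\ll\sum_{T\leq z<Q}z^\ep\left(X^{2/n}z^{4/n-2}+\log X\right)\ll X^{2/n}T^{-1/4}+X^{\sigma+\ep},\]
because $4/n-2\leq-4/3$.
\end{proof}

Taking $T=1$ proves Theorem \ref{hyper}.(1). For the rest of the section suppose $m<(g-1)/4$, which is equivalent to $\sigma<2/n$. Let $A_\Phi$ be the area of $\{|\Phi|\leq1\}\subset\BR^2$, which is finite since $n\geq3$. Put
\[c_\Phi=A_\Phi\prod_p\int_{\BZ_p^2\setminus p\BZ_p^2}p^{\frac4n\lfloor v_p(\Phi(x,y))/2\rfloor}\,dx\,dy.\]

\begin{prop}\label{points}
We have $0<c_\Phi<\infty$ and $|\CR(X)|\sim c_\Phi X^{2/n}$.
\end{prop}
\begin{proof}
Fix an integer $T\geq1$ and put $z_T=\gcd(z,T!)$. This is the largest divisor of $T!$ whose square divides $\Phi(x,y)$, so it depends only on $(x,y)$ modulo $(T!)^2$. Let $\CR_T(X)\subset\CR(X)$ consist of the primitive pairs with $0<|\Phi(x,y)|\leq Xz_T^2$.

By Lemma \ref{lattice}.(2) with $q=1$, for $K\geq1$ the pairs in $\CR_T(X)$ of height greater than $KX^{1/n}$ number
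\begin{equation}\label{cusp}
O_T\left(K^{2-n}X^{2/n}+\log X\right).
\end{equation}
The others, in a given residue class, are the primitive pairs in the dilate by $X^{1/n}$ of a fixed bounded Jordan measurable set, up to $O(1)$ zeros of $\Phi$. Count them by M\"obius inversion, and let $X$ and then $K$ tend to infinity. We obtain
\[|\CR_T(X)|\sim c_TX^{2/n},\qquad c_T=A_\Phi\int z_T^{4/n}\,dx\,dy>0,\]
where the integral is over $\prod_p(\BZ_p^2\setminus p\BZ_p^2)$.

By monotone convergence, $c_T$ increases to $c_\Phi$. By Proposition \ref{tail} with $T=1$, the $c_T$ are bounded. Finally, every pair in $\CR(X)\setminus\CR_T(X)$ has $z>T$. So Proposition \ref{tail} gives the result on letting $T\to\infty$.
\end{proof}

Let $\Gamma$ be the group of $\gamma\in\mathrm{PGL}_2(\BQ)$ with $\Phi\circ\gamma\in\BQ^{\times2}\Phi$. It is well defined because $n$ is even, and finite because it permutes the roots of $\Phi$ faithfully. We prove (\ref{granville}) with
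\begin{equation}\label{kappa}
\kappa_f=\frac{c_\Phi}{2|\Gamma|}.
\end{equation}
The treatment of repeated values follows Heath-Brown \cite{HB} and Stewart--Xiao \cite{SX}.

\begin{proof}[Proof of Theorem \ref{hyper}.(2)]
The group $\Gamma$ acts on $\CR(X)/\{\pm1\}\subset\BP^1(\BQ)$ and preserves $d$. The action is free outside a fixed finite set. Hence $\CN_f(X)\leq|\CR(X)|/(2|\Gamma|)+O(1)$.

For the lower bound, let $\eta>0$. Let $\CR'\subset\CR(X)$ consist of the pairs with $z\leq T$ and height at most $KX^{1/n}$. By Proposition \ref{tail} and (\ref{cusp}), we can fix $T$ and then $K$ so that $|\CR(X)\setminus\CR'|\leq\eta X^{2/n}$ for all large $X$. Two pairs $(x_1,y_1),(x_2,y_2)\in\CR'$ with the same $d$ give a rational point on one of the finitely many smooth surfaces
\[z_2^2\,\Phi(x_1,y_1)=z_1^2\,\Phi(x_2,y_2),\qquad 1\leq z_1,z_2\leq T.\]
By Heath-Brown \cite{HB}, a smooth surface of degree $n$ in $\BP^3$ has $O(U^{4/3+16/(9n)+\ep})$ rational points of height at most $U$ outside its lines. With $U=KX^{1/n}$, this is $o(X^{2/n})$. The surface has finitely many lines, and a line not defined over $\BQ$ has at most one rational point.

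Consider a rational line through one of our points, viewed as a plane in $\BQ^4$. The two sides of the equation restrict to the same nonzero form on this plane. Suppose one of the two projections to $\BQ^2$ had rank one. Then this form would be a multiple of an $n$-th power. Since $\Phi$ is separable, the other projection would also have rank one, with the same kernel, which is absurd. So the plane is the graph of some $\gamma\in\mathrm{GL}_2(\BQ)$ with $z_1^2\,\Phi\circ\gamma=z_2^2\,\Phi$, and the two pairs lie in one $\Gamma$-orbit.

Thus, after removing $o(X^{2/n})$ pairs from $\CR'$, each value of $d$ occurs at most $2|\Gamma|$ times. By Proposition \ref{points},
\[\CN_f(X)\geq\frac{c_\Phi-\eta-o(1)}{2|\Gamma|}X^{2/n}.\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\section{Supplementary proofs}\label{supp}
\begin{proof}[Proof of Theorem \ref{finite}]
Let $\Phi=x^p+y^p$, and suppose the conductor of $\delta(t)$ has at most $p-3$ prime factors. By (\ref{one}), each of these primes divides the partial conductor of at most one of the $p$ linear factors, and no other prime divides any of them. So there are three linear factors whose product $G$ has $\ff_G(t)=(1)$. There are finitely many choices of $G$, and each leaves finitely many $t$ by Proposition \ref{key}.
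\end{proof}

\begin{proof}[Proof of Corollary \ref{sqfree}]
Discard the $O(1)$ pairs with $\Phi(x,y)=0$, and detect squarefree values by $\sum_{z^2\mid\Phi(x,y)}\mu(z)$. A sublattice of $\BZ^2$ of index $q$ has $U^2/q+O(U+1)$ points in a square of side $U$. By M\"obius inversion, each root of $\Phi$ in $\BP^1(\BZ/z^2\BZ)$ therefore accounts for
\[\frac{H^2}{\zeta(2)\,|\BP^1(\BZ/z^2\BZ)|}+O(H\log2H)\]
primitive pairs. Since $\varrho(z^2)\ll z^\ep$, the terms with $z\leq H^{1/2}$ give the main term with error $O(H^{3/2+\ep})$.

Let $Q=H^{4m/(2m+1)}\geq H^{8/5}$. By Lemma \ref{lattice}.(1), the terms with $H^{1/2}<z<Q$ contribute $O(QH^\ep)$. By (\ref{abc}) and Theorem \ref{square}, $O(QH^\ep)$ pairs occur with some $z\geq Q$, and each occurs with $O(H^\ep)$ values of $z$.
\end{proof}

\appendix
\section{Lattices and congruences}
Both lemmas below are standard. For the first, compare \cite{Gre,HB}.

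\begin{lem}\label{lattice}
Let $\Phi\in\BZ[x,y]$ be separable of degree $n$. Consider the primitive pairs of height at most $H$ with $q\mid\Phi(x,y)$.
\begin{itemize}
\item[(1)] Their number is $O(q^\ep(H^2/q+1))$.
\item[(2)] Suppose $n\geq3$ and $Y,K\geq1$. Those with $|\Phi(x,y)|\leq Y$ number $O(q^\ep(Y^{2/n}/q+\log2H))$. Those which in addition have height at least $KY^{1/n}$ number $O(q^\ep(K^{2-n}Y^{2/n}/q+\log2H))$.
\end{itemize}
\end{lem}
\begin{proof}
By Hensel's lemma, $\varrho(p^e)$ is bounded independently of $p$ and $e$. So $\varrho(q)\ll q^\ep$, and the pairs lie in $O(q^\ep)$ lattices of index $q$. A convex body symmetric about the origin, of area $A$, contains $O(A/q+1)$ primitive pairs from such a lattice. Indeed, either its lattice points are collinear and at most two are primitive, or there are $O(A/q)$ of them. This proves (1), and it handles the pairs of height at most $Y^{1/n}$ in (2).

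Suppose the height lies in $[U,2U)$ and $|\Phi(x,y)|\leq Y$. All but at most one of the complex linear factors of $\Phi$ have size $\gg U$ at $(x,y)$. So some factor has size $O(Y/U^{n-1})$. The pair therefore lies in one of $n$ symmetric convex bodies of area $O(Y/U^{n-2})$. Summing over $U=2^iKY^{1/n}\leq H$, $i\geq0$, proves (2).
\end{proof}

\begin{lem}\label{progression}
Let $f_1,\dots,f_h\in\BZ[s]$ have degree at most $D$, where $D\geq1$, and let $b\neq0$ be an integer. The set of $s\in\BZ$ with $b\mid f_i(s)$ for all $i$ is a union of at most $D^{h\omega(b)}$ residue classes.
\end{lem}
\begin{proof}
Fix $p\mid b$ and a nonconstant $f=f_i$. Suppose $|f(s)|_p\leq|b|_p$, and let $\rho\in\overline{\BQ}_p$ be a root of $f$ nearest to $s$. If $|s'-\rho|_p\leq|s-\rho|_p$, then $|s'-\rho'|_p\leq|s-\rho'|_p$ for every root $\rho'$. Hence $|f(s')|_p\leq|b|_p$. So $\{|f|_p\leq|b|_p\}$ is a union of at most $D$ discs of positive radius, each centred at a root. Each disc meets $\BZ_p$ in the empty set or in a residue class modulo some $p^e$, $e\geq0$. A constant $f_i$ imposes either no condition or an impossible one. An intersection of residue classes is empty or a residue class, so the Chinese remainder theorem finishes the proof.
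\end{proof}

\end{document}
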